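\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}

\begin{document}

\title[Non--simplifiable rectangular diagrams]
{Finiteness of Non--simplifiable\\[.1cm] Rectangular Diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a small knot, or a hyperbolic link without essential meridional tori, has only finitely many rectangular diagrams that admit no monotonic simplification. It also has only finitely many non--destabilizable Legendrian and transverse representatives. This establishes a conjecture of Dynnikov and Prasolov for these links and extends Dynnikov's theorem on the unknot to them.
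\end{abstract}

\maketitle

\section*{Introduction}

A {\em rectangular diagram} of complexity $n$ is a link diagram made of $n$ horizontal and $n$ vertical segments, no two collinear, in which the vertical segments are the overpasses. Such diagrams are the input for combinatorial link Floer homology. The complex of Manolescu, Ozsv\'ath and Sarkar \cite{MOS} has $n!$ generators. Beliakova \cite{B} replaced it by a much smaller one, which Droz \cite{Droz} implemented. The size of either complex is at least exponential in $n$, so one wants to simplify the diagram before computing.

A {\em simplification} is a sequence of cyclic permutations, exchange moves and destabilizations that contains at least one destabilization. Stabilizations are not allowed. Dynnikov \cite{Dy} proved that every diagram of the unknot simplifies to the square. For other knots the process can stop at a diagram that is not minimal, see \cite{CN,Mono}. This raises the question of how large a non--simplifiable diagram of a given link can be. Dynnikov and Prasolov \cite{DP3} conjectured that every link type has only finitely many such diagrams.

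By their work \cite{DP1}, the conjecture is equivalent to a question of Etnyre and Ng \cite[Question 61]{EN}, as explained in \cite{DP2}: does a link type contain only finitely many non--destabilizable Legendrian links? The answer is positive for the unknot \cite{EF}, torus knots and the figure eight knot \cite{EH}, twist knots \cite{ENV} and certain cables \cite{ELT}. In each of these cases it comes from a complete classification.

For a general knot type, Colin, Giroux and Honda \cite{CGH} proved that there are finitely many Legendrian knots with a {\em given} Thurston--Bennequin number $\tb$. Etnyre \cite{Et} showed that a Legendrian knot with large rotation number destabilizes. The missing ingredient is a lower bound for $\tb$ on non--destabilizable representatives. No such bound of the form $\overline{\tb}-C$ holds for all knots at once, where $\overline{\tb}$ is the maximal value \cite{ELT}.

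\subsection*{Main results}
Let $K\subset S^3$ be a link. A {\em meridional torus} for $K$ is a torus $T\subset S^3$ that meets $K$ transversely in a non--empty set, such that $T\setminus K$ is incompressible in $S^3\setminus K$. We show that for hyperbolic links these tori are the only possible obstruction to the missing bound.

\begin{Thm}\label{main}
Let $K$ be a hyperbolic link without meridional tori. Then $\tb$ is bounded below on the non--destabilizable Legendrian representatives of $K$.
\end{Thm}

A knot is {\em small} if every closed incompressible surface in its exterior is boundary parallel. Examples are all two--bridge knots \cite{HT} and all Montesinos knots with three rational tangles \cite{Oe}.

\begin{Thm}\label{finite}
Let $K$ be a small knot, or a hyperbolic link without meridional tori.
\begin{itemize}
\item[(a)] $K$ has only finitely many non--simplifiable rectangular diagrams.
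\item[(b)] $K$ has only finitely many non--destabilizable Legendrian representatives, and only finitely many non--destabilizable transverse ones.
\item[(c)] There is a finite set of closed braids, to one of which every closed braid representing $K$ can be reduced by conjugations, exchange moves and destabilizations.
\end{itemize}
\end{Thm}

Part (c) extends the theorem of Birman and Menasco on the unlink \cite{BM}. Our bounds come from a compactness argument and are not effective. We prove nothing about satellite links or about links that do have a meridional torus.

The proof starts from the method of \cite{CGH}. One makes the edges of a cell decomposition Legendrian with as little twisting as possible, and the dividing sets on the faces then define a branched surface that carries only tori. Lemma \ref{helix} contains a version of their holonomy lemma. Guyard's thesis \cite{Gu} adapts the same method to transverse knots. In our situation the twisting along the link is unbounded and cannot be minimized, so we pass to a limiting measured lamination. The main new step is Lemma \ref{compress}, which turns a compressing disc for this lamination into a destabilization of the link. The argument then ends with the technique of Floyd and Oertel \cite{FO}, see also \cite{GO}.

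The paper is organized as follows. Section \ref{frames} puts a Legendrian link in a normal form. Section \ref{limit} constructs the lamination. Theorem \ref{main} is proved in Section \ref{incompr}, and Theorem \ref{finite} in Section \ref{appl}.

\section{Frames}\label{frames}

\subsection{Convex surfaces}
Let $\xi$ be the standard contact structure on $S^3$. We write $\tw(\alpha,\Sigma)$ for the twisting of $\xi$ along a Legendrian arc $\alpha$ relative to a surface $\Sigma\supset\alpha$. Our local model is $\R^3$ with
$$\xi_0=\ker(\cos z\,dx-\sin z\,dy).$$
Vertical lines are Legendrian, and the horizontal line contained in $\xi_0$ turns clockwise at unit speed as $z$ grows. A vertical half--plane is convex. It is tangent to $\xi_0$ along horizontal rays, called {\em divides}, which are $\pi$ apart and alternate with the dividing curves. A vertical segment of length $\ell$ has twisting $-\ell/2\pi$ relative to such a half--plane.

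A smooth curve in the $(x,y)$--plane has Legendrian {\em lifts}, obtained by choosing $z$ so that $\xi_0$ contains the tangent of the curve. A lift has twisting zero relative to the vertical surface over the curve. We allow corners where a lift meets a vertical segment. Rounding such a corner changes the twisting by a universally bounded amount.

Let $\Sigma$ be a disc with Legendrian boundary, such that each smooth boundary arc has negative twisting. We use the following facts, see \cite{Gi}, \cite[Section 3]{Ho} and \cite{EH}.
\begin{itemize}
\item[(C1)] A small perturbation makes $\Sigma$ convex. It fixes $\partial\Sigma$ and any part of a collar that is already a vertical half--plane. The dividing set has no closed curves, and it has $2t$ ends on a boundary arc of twisting $-t$.
\item[(C2)] A rectangle in $\Sigma$ containing only parallel dividing arcs can be given the characteristic foliation of a vertical rectangle in the model. Its neighborhood is then isomorphic to a neighborhood of that vertical rectangle.
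\item[(C3)] Suppose a dividing arc cuts off a half--disc along a boundary arc $\alpha$, and $\alpha$ contains further ends of dividing arcs on both sides of it. Then, after a perturbation, $\Sigma$ contains a bypass along $\alpha$. Hence a segment of $\alpha$ is a stabilization of an arc lying near the bypass.
\end{itemize}

\subsection{Definition of frames}
Fix a hyperbolic link type and a Legendrian representative $K=K_1\cup\dots\cup K_r$, with exterior $X$. By \cite{HRS}, $X$ has an ideal triangulation $\T$ with a strict angle structure. We need only one consequence, due to Casson (see \cite[Section 4]{La}): a normal torus in $\T$ contains no quadrilaterals. Recall also that a connected normal surface made of triangles is a boundary parallel torus.

View $X$ as a union of truncated tetrahedra. In the solid torus around $K_j$ choose a meridian disc whose boundary is transverse to the triangulation of $\partial X$. A thin neighborhood of this disc is a cylinder, and the rest of the solid torus is a ball $Z_j$. The arc of $K_j$ in the cylinder is called a {\em link edge}, and the edges of $\T$ are called {\em free edges}. Let $G$ be the union of $K$ and the free edges.

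Extend the hexagons of $\T$ radially through the cylinders up to the link edges, and call the results {\em faces}. The boundary of a face runs alternately along edges and along the balls $Z_j$. Its arcs on the edges are its {\em sides}. The faces and the balls cut $S^3$ into {\em cells}, which are $3$--balls, one for each tetrahedron. The arcs along which two faces of a cell meet are the sides of that cell.

We put this picture in standard position once and for all.
\begin{itemize}
\item Shrink $Z_j$ into a Darboux ball $U_j$ that meets $K$ in a standard diameter, and make the free edges Legendrian.
\item Identify a neighborhood of each edge $e$, its {\em tube}, with a neighborhood of a segment of the $z$--axis in which the faces are vertical half--planes. Let $\ell_e^0$ be the length of this segment. We can make $\ell_e^0$ as large as we wish by winding the faces about $e$ and undoing the winding inside the balls.
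\item Trim and perturb the faces inside the $U_j$, so that each boundary arc between two sides is Legendrian, has negative twisting, and starts and ends along the first divides of the tubes.
\end{itemize}
Let $Z$ be the union of the balls $Z_j$ and the parts trimmed off.

Now let $L=L_1\cup\dots\cup L_r$ be any Legendrian link of the same type. After a Legendrian isotopy it agrees with $K$ in the balls $U_j$. A {\em frame} for $L$ is an orientation preserving diffeomorphism $g$ of $S^3$ that is the identity near $Z$, takes $K$ to $L$, and takes every edge to a Legendrian arc with negative twisting relative to the faces. By the neighborhood theorem we may isotope $g$ so that the new edges have tubes as above. Their {\em lengths} $\ell_e>0$ lie in $\ell_e^0+2\pi\mathbb Z$. For the link edge on $K_j$ we have
\begin{equation}\label{length}
\ell_e=\ell_e^0+2\pi\bigl(\tb(K_j)-\tb(L_j)\bigr).
\end{equation}
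By the Bennequin inequality we can choose $\ell_e^0$ so that the right hand side is positive for every $L$. Free edges can be approximated by Legendrian arcs of very negative twisting. Hence every $L$ has a frame.

From now on $L$ is non--destabilizable, and its frame is {\em minimal}: the sum of the lengths of the free edges is as small as possible. We omit $g$ from the notation. Minimality means that no diffeomorphism fixing $L$ and a neighborhood of $Z$ can shorten some free edges of length more than $2\pi$ and leave the others unchanged. (If a length becomes non--positive, we stabilize that edge until it is positive again.) Below, ``bounded'' means bounded independently of $L$.

\subsection{Shortening of edges}
Let $\alpha$ be a segment of an edge $e$. A disc $\Sigma$ with $\alpha\subset\partial\Sigma$ is {\em adapted} to $\alpha$ if it is a vertical half--plane along $\alpha$, and its interior misses $L$ when $e$ is a link edge and misses $G\cup Z$ when $e$ is free. A face is adapted to each of its sides.

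\begin{lem}\label{bigon}
In a convex disc adapted to $\alpha$, every dividing arc with both ends on $\alpha$ has an end within distance $4\pi$ of $\partial\alpha$.
\end{lem}

\begin{proof}
Otherwise the arc surrounds an outermost one, which cuts off a half--disc far from $\partial\alpha$. By (C3) there is a bypass along $e$. If $e$ is a link edge, it destabilizes $L$. If $e$ is free, it shortens $e$ by $2\pi$ without touching the rest of $G\cup Z$. Both are impossible.
\end{proof}

\begin{lem}\label{shortcut}
There is a constant $C$ with the following property. Let $\Delta$ be a disc adapted to $\alpha$, with $\partial\Delta=\alpha\cup\beta$. Assume that $\beta$ is Legendrian, leaves $\alpha$ along divides, and that its interior misses the same set as the interior of $\Delta$. Then
$$|\tw(\alpha,\Delta)|\le C+\max\{0,-\tw(\beta,\Delta)\}.$$
\end{lem}

\begin{proof}
If necessary, stabilize $\beta$ just enough to make its twisting negative. Then make $\Delta$ convex. By Lemma \ref{bigon}, all but a bounded number of the $2|\tw(\alpha,\Delta)|$ ends on $\alpha$ belong to dividing arcs that end on $\beta$. The claim follows from (C1).
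\end{proof}

\subsection{Bands}
Make all faces convex. The boundary arcs in $Z$ do not depend on $L$, so a bounded number of dividing arcs end on them. By Lemma \ref{bigon}, a bounded number of dividing arcs have both ends on one side. All other arcs join two different sides of a face. They fall into a bounded number of families of consecutive parallel arcs. Applying (C2) to each family, we obtain the following.

\begin{pro}\label{bands}
Each face contains a bounded number of disjoint rectangles, called bands, that join different sides and cover every side except for a set of bounded length. Each band has a neighborhood isomorphic to that of a vertical rectangle in the model, and its vertical fibers agree with those of the tubes at its ends.
\end{pro}

In particular, the divides of a band identify its two ends isometrically.

\section{The limit lamination}\label{limit}

In this section and the next, $L^1,L^2,\dots$ are non--destabilizable representatives of $K$ with $\tb(L^i)\to-\infty$, equipped with minimal frames. We will construct a meridional torus.

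\subsection{Passing to the limit}
Let $s_i$ be the largest length of an edge in the frame of $L^i$. By \eqref{length}, $s_i\to\infty$. Pass to a subsequence in which the combinatorial pattern of the bands is constant, and the lengths of the edges and the positions of the bands converge after division by $s_i$. Keep only those tubes and bands whose limiting size is positive.

The limiting tubes and thickened bands form a non--empty set $N^\circ\subset S^3\setminus Z$, which we draw in the fixed picture of $K$. It is fibered by vertical intervals and foliated by horizontal surfaces. Limiting length is a measure on the fibers that is invariant under this foliation. On every side the limiting bands cover the whole limiting edge. The horizontal levels through the boundaries of the bands are {\em singular}. There we always consider the two leaves obtained as limits from above and from below.

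A compact two--sided piece $P$ of a leaf has a {\em collar} $P\times[0,\delta]$ made of pieces of leaves, whose fibers have measure $\delta>0$. After shrinking the interval slightly at both ends, the collar can be {\em transferred} to the frame of $L^i$ for all large $i$. Up to an isotopy preserving $G$ and $Z$, it becomes a set fibered by Legendrian intervals, and heights are multiplied by $s_i$ with an error $o(s_i)$.

The lifts of a fixed curve in $P$ deviate from the horizontal by $o(s_i)$. Indeed, in each band and in each tube a lift changes its height only by the angle through which the curve turns, and the identifications given by the bands converge after rescaling.

The bands also induce a foliation by curves on a part of the boundary of each cell.

\begin{lem}\label{closed}
Every non--singular leaf on the boundary of a cell is a closed curve that crosses each side at most once.
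\end{lem}

\begin{proof}
Such a leaf can be continued forever, so it visits some side twice. Suppose two consecutive visits are at different points $p$ and $q$. The part of the leaf between them, together with the segment $[p,q]$, is a simple closed curve on the boundary of the cell.

Push this part of the leaf slightly into the cell, keeping its ends fixed. Transfer it and take a lift $\beta$. The ends of $\beta$ bound a segment $\alpha$ of length $|p-q|s_i+o(s_i)$. The curve $\alpha\cup\beta$ bounds a disc $\Delta$ in the cell that is adapted to $\alpha$. The twisting $\tw(\beta,\Delta)$ is bounded, because the vertical surface along $\beta$ is parallel to the boundary of the cell. This contradicts Lemma \ref{shortcut} for large $i$.
\end{proof}

These closed curves form finitely many parallel families. Fill each family by parallel discs in the cell, which we call {\em tiles}. This enlarges $N^\circ$ to a fibered neighborhood $N$ of a branched surface, with a measured horizontal foliation. Opening up the singular levels gives a non--empty measured lamination $\lambda$. The link $K$ meets $N$ in fibers. A point of $K$ on a surface is called a {\em puncture}.

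\subsection{Winding numbers}
A surface in $N^\circ$ transverse to the fibers becomes, in the frame of $L^i$, a surface transverse to Legendrian arcs. Its characteristic foliation is therefore a line field without singularities.

Let $c$ be a simple closed curve with an annular neighborhood on such a surface, and let $\sigma$ be one of its two sides. Orient $c$ as the boundary of $\sigma$. Let $d(c,\sigma)$ be the number of turns made by the tangent of $c$ relative to the line field. This integer may depend on $i$. It does not change when $c$ is moved along the fibers, and it changes sign when $\sigma$ is replaced by the opposite side. If the line field extends over a compact surface $\Omega$ that is bounded by $c$ and lies on the side $\sigma$, then $d(c,\sigma)=\chi(\Omega)$.

Let $c$ lie in a leaf, and put $d=d(c,\sigma)$. A lift of $c$ changes its height by $2\pi|d|$ in each circuit, so $d=o(s_i)$. Draw the vertical annulus over $c$ as a round cylinder with $\sigma$ inside. Since the contact planes turn clockwise, a lift is then a left--handed helix if $d>0$ and a right--handed one if $d<0$.

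\begin{lem}\label{helix}
Let $c\subset N^\circ$ lie in a leaf and bound an embedded disc $D\subset S^3$ that coincides near $c$ with the side $\sigma$ of the leaf. The following holds for large $i$.
\begin{itemize}
\item[(a)] $d(c,\sigma)\ne0$.
\item[(b)] Suppose that the other side of $c$ is joined to an edge $e$ by a horizontal radial arc in the tube of $e$, which meets $D$ only at its end. Suppose that $D$ misses $K$ if $e$ is a link edge, and misses $G\cup Z$ if $e$ is free. Then $d(c,\sigma)=1$.
\end{itemize}
\end{lem}

\begin{proof}
Choose the collar so thin that the vertical annulus $A$ over $c$ meets $D$ only in $c$, and transfer it. If $d=0$, a lift of $c$ closes up to a Legendrian unknot with $\tb=0$. This contradicts the Bennequin inequality and proves (a).

For (b), thicken $A\cup D$ on the side $\sigma$. We get a solid cylinder $D^2\times I$ with lateral boundary $A$. It misses $L^i$, respectively $G\cup Z$. Fix an integer $m>0$. Let $\beta$ be a lift of the path that starts on $e$, follows the radial arc slightly into the cylinder, runs $m$ times parallel to $c$, and returns to $e$. There is room for $\beta$ in the collar because $d=o(s_i)$. Its ends bound a segment $\alpha\subset e$ with twisting $-|d|m+O(1)$.

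Choose the coordinates on the cylinder so that $\beta$ is a round helix in it. Let $\Delta$ be the union of the vertical rectangle between $\alpha$ and $A$ and of the chords, in the discs $D^2\times\{z\}$, that join this rectangle to $\beta$. Then $\Delta$ is an embedded disc adapted to $\alpha$.

Along the helix the contact framing agrees with the framing given by the normal of $A$. This normal turns $m$ times about the axis, while the chords do not turn at all. Hence
$$\tw(\beta,\Delta)=\begin{cases}-m+O(1)&\text{if } d>0,\\ +m+O(1)&\text{if } d<0.\end{cases}$$
The terms $O(1)$ come from the ends of $\beta$ and do not depend on $m$ or $i$. Lemma \ref{shortcut} gives $dm\le m+O(1)$ in the first case and $|d|m\le O(1)$ in the second. For large $m$ this forces $d=1$.
\end{proof}

\begin{cor}\label{tori}
For large $i$, the line field of any surface in $N$ transverse to the fibers extends over its tiles. Every closed connected surface in $N$ transverse to the fibers is a torus.
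\end{cor}

\begin{proof}
Apply Lemma \ref{helix}(b) to one tile $D$ of each family and to an edge that it passes. We get $d=1=\chi(D)$, so the line field extends. A closed surface in $S^3$ with a line field is a torus.
\end{proof}

\subsection{Every leaf meets the link}
A measured lamination is the union of finitely many minimal sublaminations without compact leaves and finitely many families of parallel compact leaves \cite{MS}. We call these its {\em components}.

\begin{lem}\label{meets}
Every leaf of $\lambda$ meets $K$. So does every non--compact subsurface of a leaf that is closed in the leaf and has compact boundary.
\end{lem}

\begin{proof}
A subsurface as in the statement accumulates on a non--empty closed union of leaves, hence on its whole component. Since $K$ is transverse to $\lambda$, it suffices to prove that every component meets $K$.

Suppose a component misses $K$. By Lemma \ref{closed}, its tiles are normal triangles and quadrilaterals of $\T$. Their weights solve the matching equations, so there is a normal surface that uses exactly the same types of tiles. By Corollary \ref{tori} it is a union of tori, and so it has no quadrilaterals. The component is therefore a family $T\times[0,\delta]$ of boundary parallel tori. It meets $G$ in vertical segments of free edges, one over each point $p\in G\cap T$.

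Choose a circle action on $T$ whose orbits are meridians, such that the orbits $c_p$ through the points $p$ are distinct and lie in $N^\circ$. Since the line field extends over $T$, all the $c_p$ have the same winding number $d$ with respect to coherently chosen sides. A meridian bounds a disc in $S^3$ transverse to $T$, so $d\neq 0$ by Lemma \ref{helix}(a).

Work in the frame of $L^i$. For each $p$, replace a piece of the vertical segment over $p$ by $m$ circuits of a lift of $c_p$. All these helices wind in the same sense. Hence the new graph is the image of $G$ under the $m$--th power of a Dehn twist along $T$, which fixes $L^i$ and $Z$. The twist carries the framing of the vertical segment to that of the annulus over $c_p$, relative to which the helix has twisting zero. Each replacement thus shortens an edge by $2\pi|d|m-O(1)$. For large $m$ and $i$ this contradicts minimality.
\end{proof}

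\section{Incompressibility}\label{incompr}

\subsection{Guts}
The completed complement of $\lambda$ is the union of two parts. One is the closure $W$ of $S^3\setminus N$, called the {\em guts}. The other is the $I$--bundle $J$ created by opening up the singular levels. We have $\partial W=\partial_hW\cup\partial_vW$, where $\partial_hW$ lies in leaves and $\partial_vW=W\cap J$ is a union of vertical annuli.

Any compact part of $J$ that is a union of fibers may be moved into $W$. This splits $N$, and we keep the same letters for the result. We first use this, and the fact that every leaf meets $G$, to arrange (W1) below. Then we move all compact components of $J$ into $W$, which gives (W2).
\begin{itemize}
\item[(W1)] $G$ misses $\partial_vW$ and meets every component of $\partial_hW$.
\item[(W2)] Every component of $J$ is non--compact.
\end{itemize}
The measure gives positive weights on the sectors of $N$. The branch equations have integer coefficients, so they also have a positive solution in even integers. Fix the corresponding closed surface $F\subset N$. We may position it so that $\partial_hW\subset F$ and $N$ cut along $F$ is an $I$--bundle. The surface $F$ meets $K$, and its components are tori by Corollary \ref{tori}.

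\subsection{Discs in the guts}

\begin{lem}\label{compress}
If a simple closed curve $c\subset\partial_hW\setminus K$ bounds a properly embedded disc $D$ in $W\setminus K$, then it bounds a disc in $\partial_hW\setminus K$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the leaf containing $c$, and let $\sigma$ be a side of $c$. Suppose a puncture can be reached from the opposite side by a path in $\Lambda\setminus c$. We claim that $d(c,\sigma)=1$ for large $i$.

The interior of $D$ is disjoint from $\Lambda$. Isotope $c$ in $\Lambda\setminus K$ along the path until it lies next to the puncture, and move it off the tiles. Drag $D$ along in the complement of $\lambda$. By Corollary \ref{tori} the winding number does not change. Now bend $D$ near its boundary so that it leaves $c$ along the side $\sigma$. Lemma \ref{helix}(b) applies to the link edge through the puncture, and the claim follows.

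The winding numbers of the two sides have opposite signs, so punctures can be reached from at most one side. By Lemma \ref{meets}, they can be reached from exactly one. Hence $c$ separates $\Lambda$, and on one side $\sigma$ it bounds a subsurface $\Omega$ without punctures, with $d(c,\sigma)=1$. By Lemma \ref{meets} again, $\Omega$ is compact. Thus $\chi(\Omega)=1$ and $\Omega$ is a disc.

If $\Omega$ were not contained in $\partial_hW$, it would contain a whole component of the horizontal boundary of $J$. This is impossible by (W2).
\end{proof}

Suppose a component $Y$ of $\partial_hW$ is a disc without punctures, and let $A$ be the adjacent vertical annulus. The other boundary circle of $A$ bounds a disc in $W\setminus K$ parallel to $Y\cup A$. By Lemma \ref{compress}, it bounds a disc $Y'\subset\partial_hW$ without punctures. As $S^3\setminus K$ is irreducible, the sphere $Y\cup A\cup Y'$ bounds a ball that misses $K$. Every leaf meets $K$, so this ball is a component $D^2\times I$ of $W$.

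Move all such balls from $W$ to $J$ and add them to $N$, with fibers of measure zero. This preserves (W1), (W2), Lemma \ref{compress} and the position of $F$, and it gives
\begin{itemize}
\item[(W3)] No component of $\partial_hW$ is a disc without punctures.
\end{itemize}

A {\em monogon} is a disc in $W\setminus K$ whose boundary consists of a fiber of $\partial_vW$ and an arc in $\partial_hW$.

\begin{lem}\label{monogon}
There is no monogon.
\end{lem}

\begin{proof}
Let $D$ be a monogon on the vertical annulus $A$. Compressing $A$ along $D$ gives a disc $D'\subset W\setminus K$ with boundary in $\partial_hW$. By Lemma \ref{compress}, $\partial D'$ bounds a disc $E\subset\partial_hW$ without punctures. Hence $\partial A$ bounds an annular component $Y$ of $\partial_hW$ without punctures.

The sphere $D'\cup E$, pushed into $W$, bounds a ball that misses $K$ and so contains no leaf. Thus $A\cup Y$ bounds a solid torus component $W_0$ of $W$, with meridian disc $D$. It misses $K$, and hence also $Z$. Together with a collar of $Y$ it forms a product
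$$V=W_0\cup\bigl(Y\times[0,\delta]\bigr)\cong Y\times[-1,\delta].$$
By (W1), $G\cap V$ is a non--empty union of arcs of free edges, with all their ends on $Y\times\{\delta\}$. Each arc crosses the collar twice. In the frame of $L^i$ it therefore has length at least $2\delta s_i-o(s_i)$.

Compress these arcs into $Y\times[\delta-\varepsilon,\delta]$ by an isotopy of $V$, and move them off the tiles. Arrange that they consist of finitely many horizontal and vertical pieces. The number of pieces does not depend on $\varepsilon$.

Transfer the result, replace the horizontal pieces by lifts, and round the corners. For large $i$ this does not change the isotopy class of the arcs, because lifts deviate from the horizontal by $o(s_i)$. The horizontal pieces, the corners and the change of framing contribute a bounded amount of twisting. The vertical pieces have total length at most $C_1\varepsilon s_i+o(s_i)$, with $C_1$ independent of $\varepsilon$. If $C_1\varepsilon<\delta$ and $i$ is large, every arc has become shorter. This contradicts minimality.
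\end{proof}

\subsection{Discs of contact}
In this subsection we collapse the fibers of $J$ to points. Then $N$ is foliated by horizontal surfaces, the vertical annuli become cusp curves, and $J$ becomes a union of non--compact horizontal surfaces bounded by cusp curves.

A {\em disc of contact} is an immersion of a disc $E$ into $N\setminus K$, transverse to the fibers, such that $\partial E$ covers a cusp curve and the interior of $E$ maps to the interior of $N$.

\begin{lem}\label{contact}
There is no disc of contact.
\end{lem}

\begin{proof}
Suppose there is one. Choose $E$ so that its projection to the branched surface covers as few sectors as possible, counted with multiplicity. Since $E$ is simply connected, the fibers along it can be oriented. The measure then defines a height function $h\colon E\to\R$ with $h=0$ on $\partial E$.

For $t\ge0$, flatten $\{h\ge t\}$ by pushing it down the fibers to height $t$, and let $t$ decrease from $\max h$ to $0$. Then push the negative part up in the same way. These moves do not change the projection of $E$, and they avoid $K$, which meets $N$ in fibers.

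Suppose the flattened part never touches $\partial_hW$. At the end, $E$ is immersed in a component of the collapsed $J$, with boundary going to boundary and interior to interior. So $E$ covers this component, contrary to (W2).

Otherwise consider the first moment at which the flattened part touches a component $Y$ of $\partial_hW$. The flattened part is immersed in the leaf containing $Y$. Its boundary has not been moved, so it misses the interior of $Y$. Hence a compact subsurface $\widetilde Y\subset E$ covers $Y$. Then $Y$ has no punctures, so by (W3) it is not a disc, and neither is $\widetilde Y$.

An inner boundary circle of $\widetilde Y$ covers a cusp curve and bounds a subdisc of $E$ disjoint from the interior of $\widetilde Y$. After a small push off $\partial_hW$, this subdisc is a disc of contact that covers fewer sectors. This contradicts the choice of $E$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
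Suppose $\tb$ is not bounded below. Then the constructions above apply, and we show that $F\setminus K$ is incompressible. The argument is that of \cite{FO}.

Let $B$ be the $I$--bundle obtained by cutting $N$ along $F$. Then $S^3$ cut along $F$ is the union of $B$ and $W$ along $\partial_vW$, and $K\cap B$ consists of fibers. Choose a compressing disc $D$ for $F\setminus K$ that meets $\partial_vW$ in as few curves as possible. By the usual cut and paste, each of these curves is a core circle or a fiber of a vertical annulus.

Suppose there is a circle. An innermost one bounds a subdisc in $B\setminus K$ or in $W\setminus K$. In the first case, the base of that component of $B$ is a disc without punctures, which gives a disc of contact. In the second case, Lemma \ref{compress} shows that a component of $\partial_hW$ is a disc without punctures. These contradict Lemma \ref{contact} and (W3) respectively.

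Suppose there is an arc. An outermost one cuts off a half--disc bounded by a fiber and an arc in $F$. It cannot lie in $B$, because a fiber of an $I$--bundle is not homotopic, relative to its ends, into the horizontal boundary. So it is a monogon, contrary to Lemma \ref{monogon}.

Hence $D$ lies in $B\setminus K$ or in $W\setminus K$. The horizontal boundary is incompressible in the first because it is an $I$--bundle, and in the second by Lemma \ref{compress}. So $D$ is not a compressing disc.

Thus $F\setminus K$ is incompressible, and so is each of its components. A component of $F$ that meets $K$ is a meridional torus, contrary to the hypothesis.
\qed

\section{Applications}\label{appl}

\subsection{Proof of Theorem \ref{finite}}
A small knot is trivial, a torus knot or hyperbolic. In the first two cases, every non--destabilizable Legendrian representative has maximal $\tb$ \cite{EF,EH}. In the third case there is no meridional torus. Indeed, by \cite[Theorem 2.0.3]{CGLS}, a knot in $S^3$ with an essential meridional surface has a closed essential surface in its exterior. So the conclusion of Theorem \ref{main} holds for every $K$ in the statement, and also for its mirror image.

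We recall some results of \cite{DP1}. A rectangular diagram $R$ of $K$, of complexity $n$, defines a Legendrian link $L_+(R)$ of type $K$ and a Legendrian link $L_-(R)$ of the mirror type, with
$$\tb(L_+(R))+\tb(L_-(R))=-n.$$
Every Legendrian representative of $K$ is isotopic to some $L_+(R)$. Cyclic permutations and exchange moves preserve both Legendrian types. A destabilization of $R$ preserves one of them and destabilizes the other. The main theorem of \cite{DP1} implies that $R$ admits a simplification if either of the two links is destabilizable.

(a) If $R$ is non--simplifiable, both links are non--destabilizable. Their Thurston--Bennequin numbers are then bounded below, so $n$ is bounded.

(b) Let $L=L_+(R)$ be non--destabilizable. No simplification of $R$ changes $L_+(R)$, so we may take $R$ non--simplifiable. By (a) there are finitely many such $L$.

A transverse link is the positive push--off of a Legendrian link. Negative stabilization of the Legendrian link preserves the push--off, and positive stabilization stabilizes it \cite{EH}. Hence a non--destabilizable transverse link is the push--off of a non--destabilizable Legendrian link, and there are finitely many of these.

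(c) Every closed braid is the braid associated with some rectangular diagram. Up to conjugations and braid exchange moves, cyclic permutations and exchange moves of the diagram preserve this braid, and a destabilization of the diagram preserves it or destabilizes it \cite{NT}. So the braids of the finitely many diagrams in (a) form the required set.
\qed

\subsection{Computing with rectangular diagrams}
Let $K$ be as in Theorem \ref{finite}, and let $n(K)$ be the largest complexity of its non--simplifiable diagrams. Start with any diagram of $K$ and simplify it, in any order, for as long as possible. The process ends at complexity at most $n(K)$.

This has two consequences. First, the complex of \cite{B} for the resulting diagram has at most $4^{n(K)-1}(n(K)-1)!$ generators, however large the original diagram was. Second, $K$ can be recognized in the way \cite{Dy} recognizes the unknot: simplify the given diagram and compare the result with a fixed finite list.

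\end{document}
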